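\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Leb}{\mathcal L}
\newcommand{\bb}{\mathbf b}
\newcommand{\bg}{\mathbf g}
\newcommand{\K}{\mathsf K}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{Lagrangian Structure and Uniqueness of Trajectories for Particles Driven by Finite-Energy Waves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every bounded weak solution of finite energy of the three-dimensional relativistic Vlasov--Maxwell system is transported by a measure-preserving flow. It is therefore renormalized and conserves all Casimir functionals. The electromagnetic field is only square integrable, so the theorem applies to the global solutions provided by the theory of DiPerna and Lions (1989).
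The same scheme shows that the Bohmian trajectories of an $N$-body Coulomb system exist globally and are unique whenever the initial wave function lies in $H^\alpha$ with $\alpha>1/2$, and in particular for every state of finite energy.
The proofs transfer to a deterministic setting the treatment of additive functionals that Butkovsky, L\^e and Matsuda developed for fractional SDEs. The role of the noise is played by the oscillation of a wave as seen from a slower particle.
\end{abstract}

\tableofcontents

\section{Introduction}
Fix $T>0$ and a Borel vector field $\bb$ on $[0,T]\times\R^k$. We study the equation
\begin{equation}\label{ode}
\dot\gamma_t=\bb(t,\gamma_t),\qquad t\in[0,T],
\end{equation}
when $\bb$ is generated by a wave. DiPerna and Lions \cite{DL89b} and Ambrosio \cite{Amb04} showed that the Lipschitz condition on $\bb$ can be relaxed to Sobolev or $BV$ regularity, if one only asks for a flow defined almost everywhere. A wave of finite energy does not have this much regularity.

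The main example is the relativistic Vlasov--Maxwell system for a density $f(t,x,p)\ge0$, $x,p\in\R^3$:
\begin{gather}
\partial_tf+\hat p\cdot\nabla_xf+(E+\hat p\times B)\cdot\nabla_pf=0,\label{vlasov}\\
\partial_tE-\nabla\times B=-j,\quad \partial_tB+\nabla\times E=0,\quad \dv E=\rho,\quad \dv B=0.\label{maxwell}
\end{gather}
Here $\langle p\rangle=(1+|p|^2)^{1/2}$, $\hat p=p/\langle p\rangle$, $\rho=\int f\,dp$ and $j=\int\hat pf\,dp$. The characteristics solve
\begin{equation}\label{lorentz}
\dot X=\hat P,\qquad \dot P=E(t,X)+\hat P\times B(t,X).
\end{equation}
Global weak solutions for bounded data of finite energy go back to DiPerna and Lions \cite{DL89a}; see Rein \cite{Rei04} for the relativistic system. The construction gives $E,B\in L_\infty L_2$ and the inequalities $\|f_t\|_{L_q}\le\|f_0\|_{L_q}$. It leaves open whether $f$ is constant along characteristics, whether $\beta(f)$ solves \eqref{vlasov} for nonlinear $\beta$, and whether these inequalities are equalities.

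For the Vlasov--Poisson system the field is one derivative smoother than the charge, and Ambrosio, Colombo and Figalli \cite{ACF17} established the Lagrangian structure of weak solutions. For a general force, Bouchut \cite{Bou01} needs $BV$ regularity, and Champagnat and Jabin \cite{CJ10} treat autonomous forces in $H^{3/4}\cap L_\infty$. The work closest to ours is that of Jabin and Masmoudi \cite{JM15}. They construct the flow of \eqref{lorentz} for $L_2$ fields that solve Maxwell's equations \emph{in vacuum}. For the coupled system, the results known to us are conditional. Bardos, Besse and Nguyen \cite{BBN20} prove renormalization under fractional Sobolev regularity of both $f$ and $(E,B)$. Borrin \cite{Bor} obtains a flow when certain derivatives of the current are integrable.

A second example is the guiding equation of Bohmian mechanics,
\begin{equation}\label{bohm}
\dot X=\operatorname{Im}\frac{\nabla\psi}{\psi}(t,X),\qquad i\partial_t\psi=-\tfrac12\Delta\psi+V\psi .
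\end{equation}
Global existence and uniqueness for $|\psi_0|^2$-almost every starting point were proved by Berndl, D\"urr, Goldstein, Peruzzi and Zangh\`i \cite{BDGPZ} and by Teufel and Tumulka \cite{TT05}, for smooth wave functions. Carlen \cite{Car84} constructed the stochastic counterpart of \eqref{bohm}, Nelson's diffusion, under a finite-energy condition. To our knowledge, the deterministic problem has remained open at that level. The velocity is then only in $L_2(|\psi|^2dx)$, and $\psi$ may be unbounded and discontinuous.

We settle the Vlasov--Maxwell problem without any additional assumption (Theorem~\ref{thm:vm}). We also solve \eqref{bohm} in a class larger than the energy space (Theorem~\ref{thm:bohm}). The approach comes from regularization by noise \cite{CG16,Le20}, and specifically from the recent work of Butkovsky, L\^e and Matsuda \cite{BLM26}.

Section~\ref{sec:main} states the results and explains the method. Section~\ref{sec:prelim} gathers tools. Section~\ref{sec:key} estimates integrals of waves along trajectories, and Section~\ref{sec:uniq} deduces uniqueness from these estimates. The main theorems are proved in Section~\ref{sec:proofs}. Appendix~\ref{app} contains a local smoothing estimate for Coulomb Hamiltonians.

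\section{Main results}\label{sec:main}
We write $\Leb$ or $|\cdot|$ for Lebesgue measure, and $e_t(\gamma)=\gamma_t$. An \emph{integral curve} is an absolutely continuous path satisfying \eqref{ode} for a.e.\ $t$.

\begin{definition}
A \emph{generalized flow} of \eqref{ode} is a finite Borel measure $\eta$ on $C([0,T];\R^k)$ concentrated on integral curves. It is \emph{regular} if $(e_t)_\#\eta\le L\Leb$ for some $L$ and all $t$. It is \emph{non-branching} if it is concentrated on a Borel set on which every $e_t$ is injective.
\end{definition}

A \emph{finite-energy weak solution} of \eqref{vlasov}--\eqref{maxwell} is a distributional solution on $(0,T)$ such that $f\ge0$ is bounded and
\[
\operatorname*{ess\,sup}_{t\in[0,T]}\Big(\iint\langle p\rangle f_t\,dx\,dp+\|E_t\|_{L_2}^2+\|B_t\|_{L_2}^2\Big)<\infty .
\]
We always use the representative that is weakly continuous on $[0,T]$.

\begin{theorem}[Vlasov--Maxwell]\label{thm:vm}
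Every finite-energy weak solution $(f,E,B)$ has the following properties.
\begin{enumerate}
\item[(i)] \emph{(Lagrangian structure)} There are a Borel set $D\subset\{f_0>0\}$ with $|\{f_0>0\}\setminus D|=0$ and a Borel family $(Z(z))_{z\in D}$ of integral curves of \eqref{lorentz} on $[0,T]$, with $Z_0(z)=z$. For each $t$, the map $Z_t$ is injective, it sends $\Leb|_D$ to $\Leb|_{\{f_t>0\}}$, and
\[
f_t(Z_t(z))=f_0(z)\quad\text{for a.e. }z\in D.
\]
\item[(ii)] \emph{(Renormalization)} The function $\beta(f)$ solves \eqref{vlasov} for every $\beta\in C^1(\R)$. For every Borel $\beta\ge0$ with $\beta(0)=0$, the integral $\iint\beta(f_t)\,dx\,dp$ does not depend on $t$. Moreover, $f\in C([0,T];L_q)$ for $1\le q<\infty$.
\item[(iii)] \emph{(Uniqueness of the flow)} Every regular generalized flow of \eqref{lorentz} is non-branching. For the given field $(E,B)$ and datum $f_0$, the function $f$ is the only bounded nonnegative solution of \eqref{vlasov} with bounded kinetic energy.
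\end{enumerate}
\end{theorem}

For the second result, let $n\ge3$ and
\begin{equation}\label{coulomb}
V(x)=\sum_{i=1}^{m}\frac{c_i}{|L_ix-a_i|},\qquad x\in\R^n,
\end{equation}
where $c_i\in\R$, $a_i\in\R^3$, and the $L_i\colon\R^n\to\R^3$ are linear surjections. After rescaling coordinates, this covers $N$ particles of arbitrary masses and charges, with or without fixed nuclei. The operator $\mathsf H=-\frac12\Delta+V$ is self-adjoint on $H^2(\R^n)$. We set the velocity in \eqref{bohm} equal to zero where $\psi=0$.

\begin{theorem}[Bohmian trajectories]\label{thm:bohm}
Let $\alpha>1/2$, let $\psi_0\in H^\alpha(\R^n)$ satisfy $\|\psi_0\|_{L_2}=1$, and put $\psi_t=e^{-it\mathsf H}\psi_0$. Then $\nabla\psi$ is locally square integrable in $(t,x)$, and for every $T>0$ the following holds.
\begin{enumerate}
\item[(i)] \emph{(Existence)} There is a Borel family $X(x)$ of integral curves of \eqref{bohm} on $[0,T]$, defined for $|\psi_0|^2$-a.e.\ $x$, such that $X_0(x)=x$. Each $X_t$ is injective and sends $|\psi_0|^2\Leb$ to $|\psi_t|^2\Leb$.
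\item[(ii)] \emph{(Uniqueness)} Every generalized flow $\eta$ of \eqref{bohm} with $(e_t)_\#\eta\le L|\psi_t|^2\Leb$ for some $L$ and all $t$ is the image of $(e_0)_\#\eta$ under $x\mapsto X(x)$.
\item[(iii)] \emph{(No nodes)} There is $\ell<2$ such that, for $|\psi_0|^2$-a.e.\ $x$, the function $t\mapsto\psi(t,X_t(x))$ agrees a.e.\ with a continuous, nowhere vanishing path of finite $\ell$-variation.
\end{enumerate}
\end{theorem}

\subsection{On the assumptions}
The proof of Theorem~\ref{thm:vm} uses the coupling only through the integrability of $\rho$ and $j$. It relies on $|\hat p|<1$, so it does not apply to the non-relativistic system. We do not claim uniqueness for the coupled system, or conservation of the total energy.

One consequence of (ii) concerns approximation schemes. Suppose that $f^n_t\rightharpoonup f_t$ weakly in $L_2$ and $\limsup_n\|f^n_t\|_{L_2}\le\|f_0\|_{L_2}$. Then the convergence is strong.

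In Theorem~\ref{thm:bohm}, the exponent $1/2$ is the one at which local smoothing starts to give $\nabla\psi\in L_{2,\rm loc}$. We do not treat the endpoint $\alpha=1/2$.

\subsection{Strategies of proofs}
\textbf{The scheme.} In \cite{BLM26}, the difference of two solutions of a fractional SDE satisfies a linear equation driven by the additive functional $\int\nabla b(r,X_r)\,dr$. The key observation there is that this functional should be estimated on average over the position of the process, rather than for the worst position. Only $L_2$-type norms of $b$ are then needed. The resulting functional has poor H\"older regularity, but it has finite $\ell$-variation for some $\ell<2$. This suffices to solve the linear equation path by path.

We follow this scheme without noise. The bound on the marginals of a generalized flow supplies the average over positions. Cancellation in time occurs because the particle is slower than the wave.

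\textbf{Schr\"odinger waves.} Suppose that $\psi\in L_2H^s$. The integral of $\nabla^2\psi$ along a trajectory behaves like $\psi(t,X_t)$, which has $s/2$ derivatives in $L_2(dt)$. Its H\"older exponent is $(s-1)/2$, so Young integration in H\"older norms would require $s>2$. In variation norms it requires only $s>1$, and local smoothing provides this.

\textbf{Maxwell waves.} Put $F=(E,B)$. The space-time frequencies that resonate with the particle lie away from the light cone, where Maxwell's equations are elliptic. This non-resonance underlies \cite{GS86,BGP04,JM15}. The resonant part of $F$ thus gains almost one derivative in $L_1$. We treat it with the logarithmic estimate of \cite{CD08}, in the spirit of \cite{BC13}.

For the other part, the integral of $\nabla F$ along a trajectory behaves like $F(t,X_t)$ and is merely in $L_2(dt)$. The equation is of second order, however, so this functional is paired only with paths whose derivative is in $L_2(dt)$. The two exponents match exactly.

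\subsection{Notation}
For a path $U$ and an interval $I$, we write $[U]_{\ell;I}$ for the $\ell$-variation on $I$, and $\|U\|_{\ell;I}=\sup_I|U|+[U]_{\ell;I}$. We omit $I$ when $I=[0,T]$. The letter $\lambda$ runs over $1,2,4,\dots$, and $(\tau,\xi)$ is dual to $(t,x)$. The \emph{spectrum} of a function is the support of its Fourier transform. Constants $C$ never depend on $\lambda$ or $\delta$. In pathwise arguments they may depend on the curves under consideration.

\section{Preliminaries}\label{sec:prelim}
\subsection{Generalized flows}
\begin{proposition}[Superposition principle, {\cite[Theorem 3.4]{AC14}}]\label{prop:sup}
Let $(\mu_t)_{t\in[0,T]}$ be a weakly continuous family of nonnegative measures of bounded mass. Suppose that $\partial_t\mu+\dv(\bb\mu)=0$ and
\[
\int_0^T\!\!\int\frac{|\bb(t,z)|}{1+|z|}\,\mu_t(dz)\,dt<\infty .
\]
Then there is a generalized flow $\eta$ with $(e_t)_\#\eta=\mu_t$ for all $t$.
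\end{proposition}

We use two elementary facts.
\begin{enumerate}
\item[(A)] If the restriction of $\eta$ to $\{\sup|\gamma|\le R\}$ is non-branching for every integer $R$, then so is $\eta$. Indeed, let $\Gamma_R$ be the corresponding sets, and keep the curves that lie in $\Gamma_R$ for all $R\ge\sup|\gamma|$.
\item[(B)] If $\eta$ is non-branching, $\mu,\nu\ll\eta$, and $(e_s)_\#\mu=(e_s)_\#\nu$ for some $s$, then $\mu=\nu$. Indeed, by the Lusin--Souslin theorem, $e_s$ is a Borel isomorphism from a set carrying $\eta$ onto its image.
\end{enumerate}

\subsection{Functions with bounded spectrum}
On $\R^k$, let $\omega(z)=c(1+|z|)^{-k-1}$, normalized so that $\int\omega=1$. For a positive diagonal matrix $A$ and a function $\varphi$, put $\varphi_A(z)=\det A\,\varphi(Az)$. We write $\varphi_\lambda$ when $A=\lambda\,\mathrm{Id}$.

\begin{lemma}\label{lem:band}
Let $g\in L_1+L_2$ have spectrum in $\{|A^{-1}\zeta|\le C_0\}$, and set $g^*=\omega_A*|g|$. Then $\|g^*\|_{L_q}\le\|g\|_{L_q}$, $|g|+|A^{-1}\nabla g|\le Cg^*$, and
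\[
|g(z)-g(z')|\le C\min(1,|A(z-z')|)\,(g^*(z)+g^*(z')).
\]
\end{lemma}
\begin{proof}
We have $g=\varphi_A*g$ for a fixed Schwartz function $\varphi$. This gives the pointwise bounds on $g$ and $\nabla g$. If $|A(z-z')|\le1$, then $g^*\le Cg^*(z)$ on the segment $[z,z']$, and the mean value theorem applies. Otherwise we use $|g|\le Cg^*$ at both points.
\end{proof}

\subsection{Paths of finite variation}
For $\ell\in[1,2)$ and continuous paths $\kappa,U$, Young's inequality \cite[Theorem~6.8]{FV10} gives
\begin{equation}\label{young}
\Big[\int\kappa\,dU\Big]_{\ell;I}\le C_\ell\,\|\kappa\|_{\ell;I}\,[U]_{\ell;I}.
\end{equation}
For a function $g$ and a path $X$ in $\R^n$, define
\[
U^g(X)_t=\int_0^tg(u,X_u)\,du,\qquad \mathsf m_\lambda(g,X;I)=\int_{\R^n}\omega_\lambda(y)\,[U^g(X+y)]_{\ell;I}\,dy .
\]

\begin{lemma}[Linearization]\label{lem:lin}
Let $g$ be bounded and continuous. Suppose that each $g(t,\cdot)$ lies in $L_2$ and has spectrum in $\{|\xi|\le C_0\lambda\}$. Then, for absolutely continuous paths $X,X'$,
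\[
[U^g(X)-U^g(X')]_{\ell;I}\le C\lambda\,\|X-X'\|_{\ell;I}\,\big(\mathsf m_\lambda(g,X;I)+\mathsf m_\lambda(g,X';I)\big).
\]
\end{lemma}
\begin{proof}
Put $Y=X-X'$, and write $g=\varphi_\lambda*g$ with convolution in $x$. This gives $[U^g(X)]_{\ell;I}\le C\mathsf m_\lambda(g,X;I)$, and likewise for $X'$. The claim follows if $\lambda\|Y\|_{\ell;I}\ge1$. Otherwise, we write
\[
g(u,X_u)-g(u,X'_u)=\int\kappa^y_u\,g(u,X_u+y)\,dy,\qquad \kappa^y_u=\varphi_\lambda(-y)-\varphi_\lambda(-y-Y_u).
\]
Since $\|\kappa^y\|_{\ell;I}\le C\lambda\|Y\|_{\ell;I}\,\omega_\lambda(y)$, we conclude by \eqref{young}.
\end{proof}

The next lemma is a pathwise substitute for the Kolmogorov criterion in variation used in \cite{BLM26}. Its hypothesis is of Haj\l asz type \cite{Haj96}.

\begin{lemma}\label{lem:chain}
Let $a\in(\frac12,1]$, and let $0\le h\in L_2([0,T])$ be finite on a set $\mathcal T$ of full measure. Let $w$ map $\mathcal T$ into a complete metric space, and suppose that
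\begin{equation}\label{haj}
\mathsf d(w_t,w_{t'})\le|t-t'|\,(h_t^2+h_{t'}^2)+|t-t'|^a(h_t+h_{t'}),\qquad t,t'\in\mathcal T.
\end{equation}
Then $w$ extends to a continuous path on $[0,T]$ of finite $1/a$-variation.
\end{lemma}
\begin{proof}
Fix $t<t'$ in $\mathcal T$. Divide $(t,t')$ into consecutive intervals $A_i$, $i\in\mathbb Z$, with $|A_i|=\frac13 2^{-|i|}(t'-t)$. Choose $t_i\in A_i\cap\mathcal T$ with $h_{t_i}^2\le|A_i|^{-1}\int_{A_i}h^2$. By \eqref{haj},
\[
\mathsf d(w_{t_i},w_{t_{i+1}})\le C(\epsilon_i+\epsilon_{i+1}),\qquad
\epsilon_i=\int_{A_i}h^2+|A_i|^{a-\frac12}\Big(\int_{A_i}h^2\Big)^{1/2}.
\]
Also by \eqref{haj}, $w_{t_i}$ tends to $w_t$ as $i\to-\infty$ and to $w_{t'}$ as $i\to\infty$. Summing over $i$, we obtain
\[
\mathsf d(w_t,w_{t'})\le C\Big(\int_t^{t'}(1+h^2)\Big)^a,
\]
where $C$ depends on $a$, $T$ and $\|h\|_{L_2}$. Both claims follow.
\end{proof}

\section{Key bounds on integral functionals}\label{sec:key}
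\subsection{Solutions of wave equations}\label{sec:wave}
Let $\Box=\partial_t^2-\Delta$, $\partial_0=\partial_t$ and $\Sigma\in C^\infty(\R^3;\R^{3\times6})$. In this subsection, $F\in L_2(\R^{1+3};\R^6)$ has compact support and satisfies
\begin{equation}\label{W}
\Box F=S+\sum_{\mu=0}^3\partial_\mu S^\mu\quad\text{with }S,S^\mu\in L_1(\R^{1+3}).
\end{equation}
We fix a regular generalized flow $\eta$ of
\begin{equation}\label{gl}
\dot X=\hat P,\qquad \dot P=\Sigma(P)F(t,X),
\end{equation}
concentrated on curves with $|P|\le R$. The law of $X_t$ then has a bounded density, so
\begin{equation}\label{kry}
\int\!\!\int_0^T|q(t,X_t)|\,dt\,d\eta\le C\|q\|_{L_1(\R^{1+3})}\quad\text{for all Borel }q.
\end{equation}
Let $\mathcal B=\{|p|<R+1\}$ and $\K=H^4(\mathcal B;\R^3)$. This Hilbert space embeds in $C^2(\overline{\mathcal B})$.

\begin{lemma}[Splitting of the field]\label{lem:split}
We can write $F=F^w+F^e$ with $F^w,F^e\in L_2$, and find $G\in H^1(\R^{1+3};\K)$ and nonnegative functions $h$ and $k_\delta$, $\delta\in(0,\frac12)$, with the following properties. First,
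\[
h\in L_2,\qquad \|k_\delta\|_{L_1}=o(\log\delta^{-1})\quad\text{as }\delta\to0 .
\]
Second, for $(t,x)$ and $(t,x')$ outside a null set and all $p\in\mathcal B$,
\begin{align}
(\partial_t+\hat p\cdot\nabla_x)G(t,x)(p)&=\Sigma(p)F^w(t,x),\label{hom}\\
\|G(t,x)-G(t,x')\|_\K&\le|x-x'|\,(h(t,x)+h(t,x')),\label{Glip}\\
|F^e(t,x)-F^e(t,x')|&\le(\delta+|x-x'|)\,(k_\delta(t,x)+k_\delta(t,x')).\label{Elip}
\end{align}
\end{lemma}
\begin{proof}
Choose $\sup_{\mathcal B}|\hat p|<c_1<c_2<1$. Let $m(\tau,\xi)$ be smooth and even. We require it to vanish near the origin and on $\{|\tau|\le c_1|\xi|\}$. For $|(\tau,\xi)|\ge1$, we require it to be homogeneous of degree zero and equal to one on $\{|\tau|\ge c_2|\xi|\}$. Define $F^w$ and $G$ by
\[
\widehat{F^w}=m\widehat F,\qquad \widehat G(\tau,\xi)(p)=\frac{m(\tau,\xi)}{i(\tau+\hat p\cdot\xi)}\,\Sigma(p)\widehat F(\tau,\xi).
\]
On the support of $m$ we have $|\tau+\hat p\cdot\xi|\ge c(1+|\tau|+|\xi|)$. The multiplier and all its $p$-derivatives are therefore $O((1+|\tau|+|\xi|)^{-1})$. By Plancherel's theorem, $G\in H^1(\R^{1+3};\K)$.

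Identity \eqref{hom} holds by construction, simultaneously for all $p$ since both sides are continuous in $p$. Inequality \eqref{Glip} is the standard pointwise bound for Sobolev functions. Here $h$ is a multiple of the Hardy--Littlewood maximal function in $x$ of $\|\nabla_xG\|_\K$.

Let $F^e=\sum_\lambda F_\lambda$ be the Littlewood--Paley decomposition of $F^e=F-F^w$ in $\R^{1+3}$. Each $F_\lambda$ is integrable because $F$ is. For large $\lambda$, the spectrum of $F_\lambda$ lies in $\{|\tau|\le c_2|\xi|\}$, where the symbol $|\xi|^2-\tau^2$ of $\Box$ is comparable to $\lambda^2$. Hence \eqref{W} gives
\[
F_\lambda=\lambda^{-2}K_\lambda*S+\lambda^{-1}\sum_\mu K^\mu_\lambda*S^\mu,
\]
with fixed Schwartz functions $K,K^\mu$ of mean zero. Continuity of translations in $L_1$ implies $\epsilon_\lambda:=\lambda\|F_\lambda\|_{L_1}\to0$. In particular, $\sum_\lambda F_\lambda$ converges to $F^e$ almost everywhere.

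Set $k_\delta=C\sum_\lambda\min(\lambda,\delta^{-1})F_\lambda^*$. Then \eqref{Elip} follows from Lemma~\ref{lem:band} and the inequality $\min(1,\lambda|y|)\le(\delta+|y|)\min(\lambda,\delta^{-1})$. Finally,
\[
\|k_\delta\|_{L_1}\le C\sum_{\lambda\le1/\delta}\epsilon_\lambda+\frac C\delta\sum_{\lambda>1/\delta}\frac{\epsilon_\lambda}\lambda=o(\log\delta^{-1}).\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:wave}
There is a Borel representative of $G$ for which $\eta$-a.e.\ curve has the following properties. The path $\bg_t=G(t,X_t)$ is continuous and lies in $H^1([0,T];\K)$. The paths $P$ and $M_t=\nabla_p\bg_t(P_t)$ lie in $H^1([0,T])$. For all $s,t\in[0,T]$,
\begin{equation}\label{ibp}
\int_s^t\Sigma(P_u)F^w(u,X_u)\,du=\bg_t(P_t)-\bg_s(P_s)-\int_s^tM_u\dot P_u\,du .
\end{equation}
\end{proposition}
\begin{proof}
Take smooth functions $G_i$ with $\sum_i\|G_i-G\|_{H^1(\R^{1+3};\K)}<\infty$. Redefine $G$ as $\lim_iG_i$ wherever this limit exists in $\K$. By \eqref{kry} and $|\dot X|\le1$, the paths $G_i(\cdot,X_\cdot)$ converge in $H^1([0,T];\K)$ for $\eta$-a.e.\ curve. They therefore converge uniformly, so the limit equals $\bg_t$ for \emph{every} $t$. Moreover,
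\[
\dot\bg_t=(\partial_tG+\hat P_t\cdot\nabla_xG)(t,X_t)\quad\text{for a.e. }t.
\]
By \eqref{hom}, $\dot\bg_t(P_t)=\Sigma(P_t)F^w(t,X_t)$. Next, \eqref{kry} with $q=|F|^2$ shows that $\dot P\in L_2$. The chain rule now gives \eqref{ibp}. It also gives $\dot M=\nabla_p\dot\bg(P)+\nabla_p^2\bg(P)\dot P\in L_2$.
\end{proof}

\subsection{Solutions of Schr\"odinger equations}\label{sec:schr}
In this subsection, $s\in(1,2)$, and $\psi\in L_2(\R;H^s(\R^n))$ has compact support in $\R^{1+n}$. We assume that $Q=i\partial_t\psi+\frac12\Delta\psi$ satisfies
\begin{equation}\label{S}
Q\in L_2,\qquad \|Q(\cdot,\cdot+y)-Q\|_{L_1}\le C|y|^{s-1}\quad\text{for all }y\in\R^n.
\end{equation}
We fix a generalized flow $\eta$ of $\dot X=\operatorname{Im}(\nabla\psi/\psi)(t,X)$ with $(e_t)_\#\eta\le L|\psi_t|^2\Leb$. Then $\eta$-a.e.\ curve spends zero time in $\{\psi=0\}$ and in any given null set, and
\begin{equation}\label{kry2}
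\int\!\!\int_0^T\frac{|q|}{|\psi|^2}(t,X_t)\,dt\,d\eta\le L\|q\|_{L_1}.
\end{equation}
Fix exponents
\[
r\in(1,s),\qquad \vartheta=\frac{r-1}2,\qquad \ell=\frac2{1+\vartheta}\in\Big(\frac2r,\,2\Big).
\]

Let $\psi=\sum_\lambda\psi^\lambda$ be a parabolic Littlewood--Paley decomposition. Thus $|\tau|^{1/2}+|\xi|$ is comparable to $\lambda$ on the spectrum of $\psi^\lambda$ when $\lambda\ge2$. We have
\begin{equation}\label{LP}
\|\psi^\lambda\|_{L_2}\le C\lambda^{-s}.
\end{equation}
On $\{|\tau|\le|\xi|^2\}$ this follows from $\psi\in L_2H^s$. Elsewhere it follows from $\widehat Q=-(\tau+|\xi|^2/2)\widehat\psi$ and $Q\in L_2$.

Apply Lemma~\ref{lem:band} with $A=\operatorname{diag}(\lambda^2,\lambda,\dots,\lambda)$, and put $g=\sum_\lambda\lambda^r(\psi^\lambda)^*\in L_2$. Outside a null set,
\begin{equation}\label{psilip}
\begin{gathered}
|\nabla\psi|\le\sum_\lambda|\nabla\psi^\lambda|\le Cg,\\
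|\psi(t,x)-\psi(t',x')|\le C\big(|x-x'|+|t-t'|^{r/2}\big)\big(g(t,x)+g(t',x')\big).
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:nodes}
For $\eta$-a.e.\ curve, $\dot X\in L_2([0,T])$, and $w_t=\psi(t,X_t)$ agrees a.e.\ with a continuous, nowhere vanishing path of finite $\ell$-variation. Moreover, for each $q\in L_1(\R^{1+n})$, we have $\int_0^T|q(t,X_t)|\,dt<\infty$ for $\eta$-a.e.\ curve.
\end{lemma}
\begin{proof}
By \eqref{kry2}, the function $\tilde h_t=g(t,X_t)/|w_t|$ is almost surely in $L_2([0,T])$. By \eqref{psilip}, $|\dot X|\le C\tilde h$. Let $h\in L_2$ be the uncentred maximal function of $\tilde h$. Then $\tilde h\le h$ a.e., and
\[
|X_t-X_{t'}|\le C|t-t'|\min(h_t,h_{t'}).
\]
Equip $\mathbb C\setminus\{0\}$ with the complete metric $\mathsf d(z,z')=\min(1,|\log(z/z')|)$, using the principal branch. It satisfies $\mathsf d(z,z')\le C|z-z'|/\max(|z|,|z'|)$. Hence \eqref{psilip} gives, for $t,t'$ in a set of full measure,
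\[
\mathsf d(w_t,w_{t'})\le C\big(|X_t-X_{t'}|+|t-t'|^{r/2}\big)(h_t+h_{t'}).
\]
This implies \eqref{haj} with $a=r/2$ and a multiple of $h$. By Lemma~\ref{lem:chain}, $w$ has a continuous version in $\mathbb C\setminus\{0\}$ of finite $2/r$-variation. Its range is compact, and $\mathsf d$ is comparable to the Euclidean distance there. This proves the first claim. The second follows from \eqref{kry2} and the boundedness of $w$.
\end{proof}

\begin{proposition}\label{prop:schr}
Put $\Theta(X;I)=\sum_\lambda\lambda\,\mathsf m_\lambda(\nabla\psi^\lambda,X;I)$. For $\eta$-a.e.\ curve, $\Theta(X;[0,T])<\infty$ and $\sup_{|I|\le\epsilon}\Theta(X;I)\to0$ as $\epsilon\to0$.
\end{proposition}
\begin{proof}
\textbf{Step 1: splitting.} We claim that $\nabla\psi^\lambda=\partial_t\Phi^\lambda+\mathcal R^\lambda$, with smooth $\Phi^\lambda$ and
\begin{equation}\label{split2}
\lambda\|\Phi^\lambda\|_{L_2}+\|\nabla\Phi^\lambda\|_{L_2}+\lambda^{-1}\|\partial_t\Phi^\lambda\|_{L_2}+\|\mathcal R^\lambda\|_{L_1}\le C\lambda^{-s}.
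\end{equation}
For $\lambda=1$ we take $\Phi^1=0$. Let now $\lambda\ge2$. Choose $m(\tau,\xi)$ smooth away from the origin and invariant under parabolic dilations, equal to one for $|\tau|\ge|\xi|^2/4$ and to zero for $|\tau|\le|\xi|^2/8$. Put $\widehat{\Phi^\lambda}=(\xi/\tau)\,m\,\widehat{\psi^\lambda}$. On its support, $|\tau|$ is comparable to $\lambda^2$. The first three bounds therefore follow from \eqref{LP}.

On the spectrum of the remainder $\mathcal R^\lambda$, both $|\xi|^2$ and $\tau+|\xi|^2/2$ are comparable to $\lambda^2$. So $\mathcal R^\lambda=\lambda^{-1}K_A*Q$, with $A$ as above and a fixed Schwartz function $K$ satisfying $\int K(t,x)\,dx=0$ for all $t$. By \eqref{S}, $\|K_A*Q\|_{L_1}\le C\lambda^{1-s}$. This proves \eqref{split2}.

\textbf{Step 2: averaging over the position.} By \eqref{split2}, the function
\[
q=\sum_\lambda\omega_\lambda*_x\Big(\lambda^{2r}\big(\lambda^2|\Phi^\lambda|^2+|\nabla\Phi^\lambda|^2+\lambda^{-2}|\partial_t\Phi^\lambda|^2\big)+\lambda^r|\mathcal R^\lambda|\Big)
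\]
is integrable. By Lemma~\ref{lem:nodes}, it is integrable along $\eta$-a.e.\ curve. Fix such a curve, with $\dot X\in L_2$. Let $\mathsf n_\lambda(y)$ denote the left-hand side of \eqref{split2}, with each norm replaced by the corresponding norm in $t\in[0,T]$ along the path $(t,X_t+y)$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{nl}
\int\omega_\lambda(y)\,\mathsf n_\lambda(y)\,dy\le C\lambda^{-r}\quad\text{for all }\lambda.
\end{equation}

\textbf{Step 3: variation.} Fix $y$ and $\lambda$. Put $\phi_t=\Phi^\lambda(t,X_t+y)$ and $D=U^{\partial_t\Phi^\lambda}(X+y)$. By the chain rule,
\[
D_t=\phi_t-\phi_0-N_t,\qquad N_t=\int_0^t\dot X_u\cdot\nabla\Phi^\lambda(u,X_u+y)\,du,
\]
and $[N]_1\le\|\dot X\|_{L_2}\,\mathsf n_\lambda(y)$. We claim that, for every interval $I=[t,t']$,
\[
|D_{t'}-D_t|\le C\lambda^{-1}\|\dot D\|_{L_2(I)}+C\lambda\|\phi\|_{L_2(I)}+[N]_{1;I}.
\]
If $|I|\le2\lambda^{-2}$, the first term suffices. Otherwise, choose $u\in[t,t+\lambda^{-2}]$ and $u'\in[t'-\lambda^{-2},t']$ at which $|\phi|\le\lambda\|\phi\|_{L_2(I)}$. Use the first term on $[t,u]$ and $[u',t']$, and the other two terms on $[u,u']$. This proves the claim.

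Squaring and summing over a partition gives $[D]_2\le C\mathsf n_\lambda(y)$. Also $[D]_1\le C\lambda\,\mathsf n_\lambda(y)$. By H\"older's inequality,
\[
[D]_\ell\le[D]_1^\vartheta\,[D]_2^{1-\vartheta}\le C\lambda^\vartheta\,\mathsf n_\lambda(y).
\]
The integral of $\mathcal R^\lambda$ along $X+y$ has $1$-variation at most $\mathsf n_\lambda(y)$. Together with \eqref{nl}, this yields
\[
\lambda\,\mathsf m_\lambda(\nabla\psi^\lambda,X;[0,T])\le C\lambda^{1+\vartheta-r}=C\lambda^{-\vartheta},
\]
which is summable. Finally, $\mathsf m_\lambda(\nabla\psi^\lambda,X;I)\le|I|\,\|\nabla\psi^\lambda\|_{L_\infty}$ for each $\lambda$. The last assertion follows by dominated convergence.
\end{proof}

\section{Uniqueness of trajectories}\label{sec:uniq}
In both proofs below we select a Borel set $\Gamma$ of full measure. We then show that two curves in $\Gamma$ that agree at a time $t_0$ agree in a neighbourhood of $t_0$. The set of times at which they agree is then open and closed, so the curves coincide.

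\begin{proposition}\label{prop:nb1}
In the setting of Section~\ref{sec:wave}, the flow $\eta$ is non-branching.
\end{proposition}
\begin{proof}
\textbf{Step 1: the good set.} Choose $\delta_i\to0$ with $\sum_i\|k_{\delta_i}\|_{L_1}/\log\delta_i^{-1}<\infty$. By \eqref{kry} and Proposition~\ref{prop:wave}, there is a Borel set $\Gamma$ of full measure whose elements have the following properties:
\begin{itemize}
\item they satisfy \eqref{gl} and the conclusions of Proposition~\ref{prop:wave};
\item they spend zero time in the null set of Lemma~\ref{lem:split};
\item $h(\cdot,X_\cdot)$ and $F^e(\cdot,X_\cdot)$ belong to $L_2([0,T])$;
\item $\int_0^Tk_{\delta_i}(t,X_t)\,dt=o(\log\delta_i^{-1})$ as $i\to\infty$.
\end{itemize}

\textbf{Step 2: the linearized equation.} Let $(X,P)$ and $(X',P')$ in $\Gamma$ agree at $t_0$. Primes will refer to the second curve. Put $Y=X-X'$ and $W=P-P'$. We treat $t\ge t_0$; the case $t\le t_0$ is symmetric.

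Insert \eqref{ibp} into \eqref{gl} for both curves and subtract. The boundary terms at $t_0$ cancel because $\bg_{t_0}=\bg'_{t_0}$. Write $M\dot P-M'\dot P'=(M-M')\dot P+M'\dot W$, and integrate the term $M'\dot W$ by parts. This gives
\begin{align*}
W_t={}&\big(\bg_t(P_t)-\bg'_t(P_t)\big)+\big(\bg'_t(P_t)-\bg'_t(P'_t)-M'_tW_t\big)\\
&+\int_{t_0}^t\big(\dot M'_uW_u-(M_u-M'_u)\dot P_u\big)\,du\\
&+\int_{t_0}^t\big(\Sigma(P_u)F^e(u,X_u)-\Sigma(P'_u)F^e(u,X'_u)\big)\,du .
\end{align*}
The second bracket is a Taylor remainder. Since $\sup_t\|\bg'_t\|_\K<\infty$, it is at most $C|W_t|^2$. As $W$ is continuous and $W_{t_0}=0$, it is at most $\frac12|W_t|$ on some interval $[t_0,t_1]$ with $t_1>t_0$.

Define
\begin{align*}
a_t&=1+h(t,X_t)+h(t,X'_t)+|\dot P_t|+|\dot M'_t|+|F^e(t,X'_t)|,\\
\bar k_t&=k_\delta(t,X_t)+k_\delta(t,X'_t),
\end{align*}
where $\delta=\delta_i$ and $i$ is large. Then $a\in L_2([0,T])$. By \eqref{Glip}, for a.e.\ $t$, the first bracket is at most $Ca_t|Y_t|$, and $|M_t-M'_t|\le C(a_t|Y_t|+|W_t|)$. Using also \eqref{Elip}, we obtain for a.e.\ $t\in[t_0,t_1]$
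\begin{equation}\label{Wb}
|W_t|\le Ca_t|Y_t|+N_t,\qquad N_t=C\int_{t_0}^t\big(a^2|Y|+a|W|+\bar k\,(\delta+|Y|)\big)\,du .
\end{equation}

\textbf{Step 3: Gr\"onwall's argument.} Put $\Psi=\delta+|Y|+N$. Since $|\dot Y|\le|W|$ and $a\ge1$, estimate \eqref{Wb} gives $\dot\Psi\le C(a^2+\bar k)\Psi$ a.e.\ on $[t_0,t_1]$. Also $\Psi_{t_0}=\delta$. Hence
\[
\log\Big(1+\frac{|Y_t|}{\delta_i}\Big)\le C\int_0^T(a^2+\bar k)\,du=o(\log\delta_i^{-1}),\qquad t\in[t_0,t_1].
\]
Letting $i\to\infty$ shows that $Y=0$ on $[t_0,t_1]$. There $\hat P=\hat P'$, and so $P=P'$.
\end{proof}

\begin{proposition}\label{prop:nb2}
In the setting of Section~\ref{sec:schr}, the flow $\eta$ is non-branching.
\end{proposition}
\begin{proof}
Let $\Gamma$ be a Borel set of full measure consisting of integral curves that satisfy the conclusions of Lemma~\ref{lem:nodes} and Proposition~\ref{prop:schr}. We also require that they spend zero time in the null set of \eqref{psilip}, and that $g(\cdot,X_\cdot)\in L_2([0,T])$.

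Let $X,X'\in\Gamma$ agree at $t_0$, and put $Y=X-X'$. Then
\[
dY_t=\operatorname{Im}\Big(\frac1{w_t}\,d\mathcal D_t+\Big(\frac1{w_t}-\frac1{w'_t}\Big)\nabla\psi(t,X'_t)\,dt\Big),\qquad \mathcal D=U^{\nabla\psi}(X)-U^{\nabla\psi}(X').
\]
The paths $w$ and $w'$ stay away from zero. So, by \eqref{psilip}, the coefficient of $dt$ is at most $k_t|Y_t|$ in modulus, where
\[
k_t=Cg(t,X'_t)\big(g(t,X_t)+g(t,X'_t)\big)\in L_1([0,T]).
\]
Again by \eqref{psilip}, $\sum_\lambda\nabla\psi^\lambda$ converges to $\nabla\psi$ in $L_1(dt)$ along both curves. Lemma~\ref{lem:lin} therefore gives
\[
[\mathcal D]_{\ell;I}\le C\big(\Theta(X;I)+\Theta(X';I)\big)\|Y\|_{\ell;I}.
\]
The path $1/w$ has finite $\ell$-variation and $\ell<2$, so \eqref{young} applies. For any interval $I\ni t_0$ we obtain
\[
\|Y\|_{\ell;I}\le2[Y]_{\ell;I}\le C\Big(\Theta(X;I)+\Theta(X';I)+\int_Ik\Big)\|Y\|_{\ell;I}.
\]
By Proposition~\ref{prop:schr}, the prefactor is less than one when $I$ is short. Since $\|Y\|_{\ell;I}<\infty$, it follows that $Y=0$ on $I$.
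\end{proof}

\section{Proofs of the main results}\label{sec:proofs}
\begin{proof}[Proof of Theorem~\ref{thm:vm}]
\textbf{Step 1: superposition.} Let $\mathsf e=\int\langle p\rangle f\,dp$. Splitting the integral at $|p|=R$ and optimizing in $R$, we get
\[
\int\frac f{\langle p\rangle}\,dp\le\inf_{R>0}\big(2\pi\|f\|_{L_\infty}R^2+R^{-2}\mathsf e\big)\le C\mathsf e^{1/2}\in L_\infty L_2 .
\]
Since $E,B\in L_\infty L_2$, Proposition~\ref{prop:sup} applies. It gives a regular generalized flow $\eta$ of \eqref{lorentz} with marginals $f_t\Leb$. In particular, $\rho_t$ is weakly continuous in $t$, so $\dv E_t=\rho_t\in L_1$ also at $t=0$ and $t=T$.

\textbf{Step 2: proof of (iii).} Extend $F=(E,B)$ to $t<0$ and $t>T$ by solving the two evolution equations in \eqref{maxwell} with $j=0$. This evolution preserves the $L_2$ norm, $\dv E$ and $\dv B$. Thus \eqref{maxwell} holds on $\R^{1+3}$, with $F\in L_\infty L_2$ and $\rho,j\in L_\infty L_1$. Consequently,
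\[
\Box E=-\partial_tj-\nabla\rho,\qquad \Box B=\nabla\times j .
\]
By the Leibniz rule, $\chi F$ satisfies \eqref{W} for every $\chi\in C_c^\infty(\R^{1+3})$. Take $\chi=1$ on $[0,T]\times\{|x|\le R\}$, and apply Proposition~\ref{prop:nb1} to the curves bounded by $R$. By fact (A), we conclude:
\begin{equation}\label{allnb}
\text{for any smooth $\Sigma$, every regular generalized flow of \eqref{gl} is non-branching.}
\end{equation}
This includes \eqref{lorentz}. Let $f'$ be a second solution as in (iii). Step 1 gives a flow $\eta'$ for $f'$. Applying fact (B) to $\eta+\eta'$ shows that $\eta=\eta'$, and so $f=f'$.

\textbf{Step 3: incompressibility.} Let $\Gamma$ be a Borel set of integral curves carrying $\eta$ on which every $e_u$ is injective. Fix $s,t\in[0,T]$. Let $\Gamma'\subset\Gamma$ be a Borel set of curves bounded by $R$, on which $f_s(\gamma_s)>0$ and $f_t(\gamma_t)>0$. By injectivity,
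\begin{equation}\label{vol}
|e_u(\Gamma')|=\int_{\Gamma'}\frac{d\eta}{f_u(\gamma_u)},\qquad u\in\{s,t\}.
\end{equation}
We claim that $|e_s(\Gamma')|\le|e_t(\Gamma')|$. Take $\theta\in C_c^\infty(\R^3)$ equal to one near $\{|p|\le R\}$, and define $\Sigma$ by
\[
\Sigma(p)F=\nabla_p\times\Big(\theta(p)\big(\tfrac12E\times p+\langle p\rangle B\big)\Big).
\]
This force is divergence free and compactly supported in $p$. It equals $E+\hat p\times B$ for $|p|\le R$.

Mollify $F$, and transport the indicator of $e_s(\Gamma')$ forwards and backwards from time $s$ by the resulting smooth incompressible flows. The densities take values in $[0,1]$ and are supported in a fixed compact set. A weak-$*$ limit solves the continuity equation associated with \eqref{gl} and has the same value at time $s$. Proposition~\ref{prop:sup} gives a generalized flow $\nu$ of \eqref{gl} with
\[
(e_s)_\#\nu=\Leb|_{e_s(\Gamma')},\qquad (e_u)_\#\nu\le\Leb\quad\text{for all }u.
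\]
By \eqref{allnb}, the flow $\nu+\eta|_{\Gamma'}$ is non-branching. By fact (B), $\nu=f_s(\gamma_s)^{-1}\eta|_{\Gamma'}$. Therefore
\[
|e_s(\Gamma')|=\nu(\Gamma')\le(e_t)_\#\nu\,\big(e_t(\Gamma')\big)\le|e_t(\Gamma')|,
\]
as claimed. Exchanging $s$ and $t$ gives equality. Since $R$ and $\Gamma'$ are arbitrary, \eqref{vol} implies
\begin{equation}\label{const}
f_t(\gamma_t)=f_s(\gamma_s)\quad\text{for $\eta$-a.e. }\gamma.
\end{equation}

\textbf{Step 4: proof of (i) and (ii).} Remove from $\Gamma$ the null set where $f_0(\gamma_0)=0$. Put $D=e_0(\Gamma)$, and let $Z$ be the inverse of $e_0|_\Gamma$. By \eqref{const},
\[
Z_\#(\Leb|_D)=f_0(\gamma_0)^{-1}\eta=f_t(\gamma_t)^{-1}\eta .
\]
The image of this measure under $e_t$ is $\Leb|_{\{f_t>0\}}$. This proves (i), and hence the conservation of $\iint\beta(f_t)$.

Let $\beta\in C^1$ with $\beta(0)=0$. Then
\[
\beta(f_t)\Leb=(e_t)_\#\Big(\frac{\beta(f_0(\gamma_0))}{f_0(\gamma_0)}\,\eta\Big).
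\]
The weight is bounded and independent of $t$, so $\beta(f)$ solves \eqref{vlasov}. Constants are solutions too, which removes the restriction $\beta(0)=0$.

Finally, weak continuity and conservation of the $L_2$ norm give $f\in C([0,T];L_2)$. Conservation of mass and Scheff\'e's lemma give continuity in $L_1$. The remaining exponents follow because $f$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bohm}]
We may assume $\alpha\le1$. By Lemma~\ref{lem:smooth}, $\psi\in L_{2,\rm loc}H^s_{\rm loc}$ for some $s\in(1,2)$, and
\[
\|\nabla\psi\|_{L_2([0,T]\times\{|x|\le R\})}\le CR^{1/2},\qquad R\ge1.
\]
Put $J=\operatorname{Im}(\bar\psi\nabla\psi)$. The equation $\partial_t|\psi|^2+\dv J=0$ holds for data in $H^2$. By approximation and the same lemma, it holds for $\psi_0$. Summing over dyadic shells,
\[
\int_0^T\!\!\int\frac{|J|}{1+|x|}\,dx\,dt\le C\sum_{i\ge0}2^{-i}\,2^{i/2}<\infty .
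\]
So Proposition~\ref{prop:sup} gives a generalized flow $\eta^0$ of \eqref{bohm} with marginals $|\psi_t|^2\Leb$.

Let $\chi\in C_c^\infty(\R^{1+n})$ equal one near $[0,T]\times\{|x|\le R\}$. We check that $\chi\psi$ satisfies \eqref{S}. Its source term is
\[
Q=V\chi\psi+\big(i\partial_t\chi+\tfrac12\Delta\chi\big)\psi+\nabla\chi\cdot\nabla\psi .
\]
The last two terms are compactly supported and lie in $L_2H^{s-1}$, so they satisfy \eqref{S}. For the first term, put $d_i=|L_ix-a_i|$. Then $d_i^{-1}\in L_{2,\rm loc}$, and $d_i^{-1}\chi\psi\in L_2$ by Hardy's inequality. Hence $V\chi\psi\in L_2$, and
\[
|\nabla(V\chi\psi)|\le C\sum_id_i^{-1}\big(|\nabla(\chi\psi)|+d_i^{-1}|\chi\psi|\big)\in L_1 .
\]
This gives \eqref{S}.

By Proposition~\ref{prop:nb2} and fact (A), every generalized flow as in (ii) is non-branching. In particular $\eta^0$ is, and inverting $e_0$ on a set carrying $\eta^0$ gives the family $X(x)$ in (i). Given $\eta$ as in (ii), apply fact (B) to $\eta+\eta^0$ and the two measures $\eta$ and $X_\#(e_0)_\#\eta$. This proves (ii). Part (iii) is Lemma~\ref{lem:nodes}.
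\end{proof}

\appendix
\section{Local smoothing for Coulomb Hamiltonians}\label{app}
Let $\chi_R=\chi(\cdot/R)$, where $R\ge1$ and $\chi\in C_c^\infty(\R^n)$ equals one on the unit ball. All time norms below are over a fixed bounded interval. We use three classical estimates.
\begin{itemize}
\item Hardy's inequality on $\R^3$: $\||y|^{-\theta}u\|_{L_2}\le C\|u\|_{H^\theta}$ for $0\le\theta<3/2$.
\item Kato smoothing on $\R^3$ \cite{KY89}: $\||y|^{-1}e^{it\Delta/2}u\|_{L_2L_2}\le C\|u\|_{L_2}$.
\item Local smoothing on $\R^n$ \cite{CS88,KPV91}: $\|\chi_Re^{it\Delta/2}u\|_{L_2H^{1/2}}\le CR^{1/2}\|u\|_{L_2}$.
\end{itemize}
The first two extend to the weights $|L_ix-a_i|$ on $\R^n$, by splitting $\R^n$ into $\ker L_i$ and its orthogonal complement.

\begin{lemma}\label{lem:smooth}
Let $V$ be as in \eqref{coulomb} and let $\alpha\in(\frac12,1]$. There is $s\in(1,2)$ such that
\[
\|\chi_Re^{-it\mathsf H}\psi_0\|_{L_2H^s}\le CR^{1/2}\|\psi_0\|_{H^\alpha},\qquad R\ge1 .
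\]
\end{lemma}
\begin{proof}
Let first $\psi_0\in H^2$. Then $\|\psi_t\|_{H^2}\le C\|\psi_0\|_{H^2}$, and $V\psi\in L_\infty L_2$. On a time interval of length $\epsilon$, Duhamel's formula and Kato smoothing give
\[
\|V\psi\|_{L_2L_2}\le C\|\psi_0\|_{L_2}+C\|V\psi\|_{L_1L_2}\le C\|\psi_0\|_{L_2}+C\epsilon^{1/2}\|V\psi\|_{L_2L_2}.
\]
Taking $\epsilon$ small and iterating, we get $\|V\psi\|_{L_2L_2}\le C\|\psi_0\|_{L_2}$ on any bounded interval. Duhamel's formula and local smoothing now yield
\begin{equation}\label{e0}
\|\chi_R\psi\|_{L_2H^{1/2}}\le CR^{1/2}\|\psi_0\|_{L_2}.
\end{equation}
By density, this holds for all $\psi_0\in L_2$.

Next, let $0<\kappa<\kappa'<\frac12$. For $y,z\in\R^3$,
\[
\big||y+z|^{-1}-|y|^{-1}\big|\le|z|^{\kappa'}\big(|y|^{-1-\kappa'}+|y+z|^{-1-\kappa'}\big).
\]
Together with Hardy's inequality, this gives $\|(Vu)(\cdot+z)-Vu\|_{L_2}\le C|z|^{\kappa'}\|u\|_{H^2}$ for $z\in\R^n$, $|z|\le1$. Hence $\|Vu\|_{H^\kappa}\le C\|u\|_{H^2}$. For $\psi_0\in H^2$, write
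\[
\tfrac12\Delta\psi=V\psi-e^{-it\mathsf H}\mathsf H\psi_0,
\]
and apply \eqref{e0} to the last term. This bounds $\Delta(\chi_R\psi)$ in $L_2H^\kappa$, and so
\begin{equation}\label{e2}
\|\chi_R\psi\|_{L_2H^{2+\kappa}}\le CR^{1/2}\|\psi_0\|_{H^2}.
\end{equation}
Interpolating between \eqref{e0} and \eqref{e2} proves the claim with $s=\frac12+\alpha(\frac34+\frac\kappa2)$. This number is less than $2$, and it exceeds $1$ when $\kappa$ is close to $\frac12$.
\end{proof}

\end{document}
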